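# Refined Gromov–Witten invariants and Nekrasov's partition function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equivariant Gromov–Witten partition function of the Calabi–Yau fivefold $K_{\mathbb P^1\times\mathbb P^1}\times\mathbb C^2$ equals Nekrasov's K-theoretic partition function of pure $SU(2)$ gauge theory, for arbitrary weights on $\mathbb C^2$. This is the refined GW/PT correspondence conjectured by Brini and Schuler, for local $\mathbb P^1\times\mathbb P^1$. The main step is a proof of the refined conifold gap in all genera, for local $\mathbb P^2$ and the other local toric del Pezzo surfaces. A Laplace transform reduces the gap to the intersection numbers of a spectral curve with one branchpoint. The gap then forces the blowup equations of Nakajima and Yoshioka.

## 1 Introduction

Nekrasov's partition function [N] depends on two weights $\epsilon_1,\epsilon_2$. When $\epsilon_1+\epsilon_2=0$, it is the Gromov–Witten partition function of a toric Calabi–Yau threefold [IK, EK, LLZ]. For general weights it is computed by the refined vertex [IKV] and by K-theoretic counts of sheaves [NO], but neither description involves stable maps.

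Brini and Schuler [BS] conjectured that the missing description is the equivariant Gromov–Witten theory of the threefold times $\mathbb C^2$. They treated the resolved conifold, and the limit $\epsilon_2\to0$ for local $\mathbb P^2$. To our knowledge, no case with a compact divisor was known for general weights.

A related prediction is the refined conifold gap of Krefl–Walcher and Huang–Klemm [KW, HK]. It says that at a conifold point the polar part of the genus $g$ free energy is a single explicit monomial. For local $\mathbb P^2$, the leading pole was found in [BS]. The unrefined gap is now proved for local $\mathbb P^2$ [Br], for toric mirror curves [CCFZ, XY], and for the quintic [CGYZ]. The limit $\epsilon_2\to0$ of local $\mathbb P^2$ is studied in [BFGW, Li].

Here we prove both statements for general weights. In the notation of section 2, they read:

**Theorem 3.2.** For $S=\mathbb P^1\times\mathbb P^1$, $\quad Z_{\rm GW}=Z_{\rm Nek}$.

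**Theorem 3.4.** For a toric del Pezzo surface $S$ and $g\ge2$, $\quad F_g^{\rm con}=(2g-3)!\,\gamma_g\,t_c^{2-2g}+O(1)$.

The method comes from Eynard [E]. There the Laplace transform of a spectral curve determines a class $e^{\sum\tilde t_k\kappa_k}$, Gamma functions give Hodge classes, and a change of kernel adds nodes. In our case the Laplace transforms have simple poles along an arithmetic progression, and their residues vanish to increasing order at the conifold point. We show that these poles contribute nothing singular.

We use some other earlier ideas. The $x$–$y$ swap was applied to free energies in [H], and to the unrefined gap in [XY]. Gap properties of cubic Hodge integrals appear in [DLYZ, LYZZ]. Theta series were used to cancel the holomorphic anomaly in [EM], and the modularity of blowup equations was studied in [HSW, Su].

## 2 Refined invariants and instantons

The weights $\epsilon_1,\epsilon_2$ are generic, and we write
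$$\lambda=-\epsilon_1-\epsilon_2,\qquad h=\epsilon_1\epsilon_2,\qquad \operatorname{sh}x=e^{x/2}-e^{-x/2},\qquad \frac1{\operatorname{sh}(\epsilon_1s)\operatorname{sh}(\epsilon_2s)}=\sum_{g\ge0}\gamma_g\,s^{2g-2}.$$
For a function $f$ of the weights, put $f^{[1]}=f(\epsilon_1,\epsilon_2-\epsilon_1)$ and $f^{[2]}=f(\epsilon_1-\epsilon_2,\epsilon_2)$.

### 2.1 Refined Gromov–Witten invariants

Let $S$ be a toric del Pezzo surface with Chern classes $c_1,c_2$. Let $\Lambda(x)=\sum_k(-x)^{-k}c_k(\mathbb E)$, where $\mathbb E$ is the Hodge bundle. We act on the fibres of $K_S\times\mathbb C^2\to S$ with weights $(\lambda,\epsilon_1,\epsilon_2)$.

**Definition 2.1** ([BS]). For $\beta\neq0$, the refined invariants are
$$N_{g,\beta}=h^{g-1}\int_{[\overline{\mathcal M}_g(S,\beta)]^{\rm vir}}\Lambda(\epsilon_1)\Lambda(\epsilon_2)\,e_\lambda(R^1\pi_*f^*K_S),$$
where $e_\lambda$ is the equivariant Euler class. We set $F_g=\sum_{\beta\ne0}N_{g,\beta}Q^\beta$ and $Z_{\rm GW}=\exp\sum_gF_g$.

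The product $hN_{g,\beta}$ is a homogeneous polynomial of degree $2g$ in the weights, so no separate genus parameter is needed.

### 2.2 Nekrasov's partition function

For Young diagrams $Y_1,Y_2$ and a box $s\in Y_i$, let
$$w_{ij}(s)=(j-i)x-\mathrm{leg}_{Y_j}(s)\,\epsilon_1+(\mathrm{arm}_{Y_i}(s)+1)\,\epsilon_2 .$$

**Definition 2.2.** We set $Z_{\rm Nek}=Z_{\rm pert}Z_{\rm inst}$, where
$$Z_{\rm inst}=\sum_{Y_1,Y_2}\mathfrak q^{|Y_1|+|Y_2|}\prod_{i,j=1}^2\prod_{s\in Y_i}\frac1{\operatorname{sh}(w_{ij}(s))\operatorname{sh}(\epsilon_1+\epsilon_2-w_{ij}(s))},$$
$$Z_{\rm pert}=\exp\Big(-\sum_{k\ge1}\frac{e^{kx}}k\,\frac{e^{k\lambda/2}+e^{-k\lambda/2}}{\operatorname{sh}(k\epsilon_1)\operatorname{sh}(k\epsilon_2)}\Big).$$
We expand it as a power series in $Q_1=e^x$ and $Q_2=\mathfrak qe^x$.

### 2.3 Mirror curves and conifold points

Let $n_1,\dots,n_\ell$ be the rays of the fan of $S$, and $D_i$ the corresponding divisors. Put $P(X)=\sum_im_iX^{n_i}$ and $\omega=dX_1dX_2/X_1X_2$. The mirror curve is $P(X)=u$, and a prime on a function of $u$ denotes $\partial_u$. The mirror map is
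$$t=-\big[\log(u-P)\big]_{X^0}=-\log u+O(1/u),\qquad Q^\beta=(-e^t)^{c_1\cdot\beta}\prod_im_i^{D_i\cdot\beta}.$$

We fix $m$ so that the $\ell$ critical points of $P$ are nondegenerate and have distinct critical values $u_j$. Let $H_j$ be the Hessian determinants in the coordinates $\log X$, and put
$$\delta_j=u-u_j,\qquad Y=\sum_j\frac1{H_j\delta_j}.$$

For a Laurent polynomial $f$, let $\varpi_j^f(s)=\frac1{2\pi}\oint f\,\omega/dP$, integrated over the vanishing cycle of $P=u_j+s$. It is holomorphic at $s=0$. Its value there is $H_j^{-1/2}$ times the value of $f$ at the critical point. Write $\varpi_j=\varpi_j^1$ and $p_j(s)=\int_0^s\varpi_j$.

The $u_j$ are the *conifold points*. The flat coordinate at $u_j$ is $t_c=\mathrm i\,p_j(\delta_j)$.

## 3 The correspondence and the gap

### 3.1 Cases already known

For an integer $N\geq0$, define
$$l_N(x)=\prod_{\substack{i,j\ge0\\i+j<N}}\operatorname{sh}(-x-i\epsilon_1-j\epsilon_2)\prod_{\substack{i,j\ge1\\i+j\le N}}\operatorname{sh}(x+i\epsilon_1+j\epsilon_2),\qquad l_{-N}(x)=l_N(-x).$$

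**Theorem 3.1.**

(a) [IK, EK, LLZ] For $S=\mathbb P^1\times\mathbb P^1$ and $\lambda=0$, one has $Z_{\rm GW}=Z_{\rm Nek}$.

(b) [NY, §4] The coefficients of $h\log Z_{\rm Nek}$ are regular at $\epsilon_1=\epsilon_2=0$.

(c) [NY, §2, with rank 2 and $d=1$] For $\nu\in\{0,\frac12\}$,
$$\sum_{\rho\in\mathbb Z+\nu}\frac{\mathfrak q^{\rho^2}}{l_{2\rho}(x)}\,Z^{[1]}_{\rm inst}(x+2\rho\epsilon_1)\,Z^{[2]}_{\rm inst}(x+2\rho\epsilon_2)=(1-2\nu)\,Z_{\rm inst}(x).$$

### 3.2 Main theorems

**Theorem 3.2.** *Let $S=\mathbb P^1\times\mathbb P^1$, and let $Q_1,Q_2$ correspond to its two rulings. Then*
$$\boxed{\ \exp\sum_{g\ge0}\ \sum_{\beta\ne0}N_{g,\beta}(\epsilon_1,\epsilon_2)\,Q^\beta=Z_{\rm Nek}(Q_1,Q_2;\epsilon_1,\epsilon_2).\ }$$

By [IKV] and [NO], the right hand side is the K-theoretic stable pair series of $K_S$. The theorem is therefore the conjecture of [BS] for this threefold.

To state the gap, we add the classical terms:
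$$\hat F_0=F_0-\frac{c_1^2}{6h}t^3,\qquad \hat F_1=F_1+\Big(c_2-c_1^2-c_2\frac{\lambda^2}h\Big)\frac t{24},\qquad \hat F_g=F_g\quad(g\ge2).$$

**Proposition 3.3.** *For $2g-2+n>0$ there are $F_{g,n}(u,A)\in\mathbb C(u)[A]$ with two properties. First,*
$$F_{g,n}(u,A_\infty)=t'^{\,n}\,\partial_t^n\hat F_g,\qquad A_\infty=t''/t'.$$
*Second, the series $\mathcal W_A(\xi)=\exp\sum_{2g-2+n>0}\hbar^{2g-2+n}F_{g,n}\,\xi^n/n!$ satisfies*
$$\partial_A\mathcal W_A=-\frac h{2Y}\,\partial_\xi^2\,\mathcal W_A.\tag{3.1}$$

These properties determine the $F_{g,n}$. Equation (3.1) is the refined holomorphic anomaly equation, proved for $\mathbb P^2$ in [BS]. As usual, the conifold frame is obtained by replacing $t$ with $t_c$:
$$A_c=t_c''/t_c',\qquad F_g^{\rm con}=F_{g,0}(u,A_c).$$

**Theorem 3.4 (refined gap).** *At each conifold point, and for $2g-2+n>0$,*
$$t_c'^{\,-n}F_{g,n}(u,A_c)=-\gamma_g\,\partial_{t_c}^{\,2g-2+n}\log t_c+\text{holomorphic}.$$
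*In particular, for $g\ge2$, the function $F_g^{\rm con}-(2g-3)!\,\gamma_g\,t_c^{2-2g}$ is holomorphic at $t_c=0$.*

By (3.1), $hF_{g,n}$ is polynomial in the weights, so the theorem includes the limits $\lambda\to0$ and $\epsilon_2\to0$. The three statements are proved in sections 4–6.

### 3.3 Examples

- The one-instanton term of Theorem 3.2 gives
$$\sum_gN_{g,(d,1)}=-\frac{\operatorname{sh}((2d+2)\lambda)}{\operatorname{sh}\lambda\,\operatorname{sh}\epsilon_1\operatorname{sh}\epsilon_2}.$$
In particular $N_{0,(1,1)}=-4/h$ and $N_{1,(1,1)}=-\frac13-\frac{7\lambda^2}{3h}$.

- In genus 2, Theorem 3.4 reads
$$F_2^{\rm con}=\frac{7\lambda^4-28\lambda^2h+24h^2}{5760\,h\,t_c^2}+O(1).$$

## 4 Laplace transforms and the graph sum

### 4.1 Givental's formula

Equip $V=H^*(S)$ with the pairing $(\alpha,\alpha')=\frac1h\int_S\alpha\alpha'/(\lambda-c_1)$. The class $e=c_1-\lambda$ is isotropic, and $e^\perp=H^0\oplus H^2$. We consider the theory of the fivefold at the point $\tau=te+\sum_i\log(-m_i)D_i$. Its mirror potential is
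$$\mathcal U=x_0(u-P)-\lambda\log x_0+\sum_{i=1,2}(x_i-\epsilon_i\log x_i).$$

We use the equivariant toric mirror theorem together with Givental's formula ([G], [CCIT, §6]; see [T, PPZ] for the action of $R$-matrices). They give the following.

- The idempotents of the quantum product $*$ correspond to the critical points of $\mathcal U$. Let $\mathcal U_j$ be the critical values.
- The theory is obtained from its topological part by the action of a symplectic $R$-matrix, whose leg factors we write as $e^{\mathcal U_j/z}\mathcal S_j(\alpha)$.
- The series $\mathcal S_j(1)$ is the stationary phase expansion of $(2\pi z)^{-5/2}\int e^{-\mathcal U/z}\,\omega\prod_i dx_i/x_i$ at the $j$-th critical point.
- For constant $\alpha$ and any derivation $\partial$ in $(u,m)$, one has $-z\,\partial\mathcal S_j(\alpha)=\mathcal S_j(\partial\tau*\alpha)$.

These results are proved with generic weights for the torus of $S$. The graph sums are symmetric rational functions of the critical points, with powers of the Hessians as denominators. Their coefficients are series in $1/u$ that are regular when those weights vanish. The critical points stay nondegenerate in this limit, so after clearing denominators we may set those weights to zero.

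Now substitute $x=x_0(u-P)$. The integral becomes a product of three Gamma integrals and of
$$\int(u-P)^a\,\omega,\qquad a=-\lambda/z .$$
By the formulas of Stirling and Mumford, the Gamma integrals produce the class $\Lambda(\lambda)\Lambda(\epsilon_1)\Lambda(\epsilon_2)$.

Following [E], we attach times $\tilde t_k$ to a series $y(z)$ by $e^{-\sum_{k\ge0}\tilde t_kz^k}=y(z)$. We put
$$\langle\phi_1,\dots,\phi_n\rangle^y_g=(h\lambda^3)^{g-1}\int_{\overline{\mathcal M}_{g,n}}\Lambda(\lambda)\Lambda(\epsilon_1)\Lambda(\epsilon_2)\,e^{\sum_k\tilde t_k\kappa_k}\prod_i\phi_i(\psi_i),$$
with $\kappa_0=2g-2+n$.

The Hessian of $\mathcal U$ is $h\lambda^3H_j/\delta_j^2$. Let $\Psi:V\to\mathbb C^\ell$ be the idempotent coordinates normalized by
$$\Psi1=(\delta_jH_j^{-1/2})_j,\qquad h\lambda^3(\alpha,\alpha')=(\Psi\alpha)^T\Psi\alpha'.$$
Let $R(z)=1+O(z)$ be the leg matrix that remains once the Gamma factors are removed. It satisfies $R(z)R(-z)^T=1$.

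The invariants are then sums over stable graphs with vertices coloured by $j$. Each graph has weight $1/|\mathrm{Aut}|$, and
$$\text{vertex: }\langle\cdots\rangle_g^{y_j},\ \ y_j=(R\Psi1)_j;\qquad\text{leg: }R(z)\Psi\alpha;\qquad\text{edge: }h\lambda^3\,\frac{1-R(z)R(w)^T}{z+w}.\tag{4.1}$$

### 4.2 Computing $R$

For a germ $f(s)$, define
$$\mathcal L_jf=a\,\delta_j^{-a}\int_0^{\delta_j}(\delta_j-s)^{a-1}f(s)\,ds=\sum_{k\ge0}\frac{f^{(k)}(0)\,\delta_j^k}{(a+1)\cdots(a+k)}.\tag{4.2}$$
This is a Laplace transform in the variable $-\log(1-s/\delta_j)$. Expanded in $z$, its coefficients are polynomials in $\delta_j$. It obeys
$$\partial_u(\delta_j^a\mathcal L_jf)=\delta_j^a\big(\mathcal L_jf'+af(0)/\delta_j\big).$$

Integrating first along the vanishing cycles gives $\frac a{2\pi}\int(u-P)^a\omega=a\,\delta_j^a\,\mathcal L_jp_j$. Hence
$$y_j=a\,\mathcal L_jp_j.\tag{4.3}$$

Put $E^f=(\varpi_j^f(0))_j$, $E=E^1$ and $\tilde E=(H_j^{-1/2}/\delta_j)_j$. Differentiating once in $u$ or in $m_i$ gives $\Psi\tau'=\lambda E$, and
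$$RE^f=(\mathcal L_j\varpi_j^f)_j\qquad\text{for }f\in\mathrm{span}(1,X^{n_1},\dots,X^{n_\ell}).\tag{4.4}$$
The first derivatives of $\tau$ span $e^\perp$. These vectors $E^f$ therefore span the hyperplane $E^\perp$, which contains $E$ and $\Psi1$.

Since $\tau''=A_\infty\tau'$, a second derivative in $u$ gives $\Psi(\tau'*\tau')=\lambda^2\tilde E$ and
$$R\tilde E=\tilde E+\frac1a\big(\mathcal L_j\varpi_j'-A\,\mathcal L_j\varpi_j\big)_j,\qquad A=A_\infty.\tag{4.5}$$
As $E^T\tilde E=Y\ne0$, equations (4.4) and (4.5) determine $R$.

### 4.3 Changing the frame: proof of Proposition 3.3

Define $R_A$ by (4.4) and (4.5), now with $A$ arbitrary. Its coefficients lie in $\mathbb C(u)[A]$, and
$$R_A(z)=R_{A_\infty}(z)\Big(1+\frac{z(A-A_\infty)}{\lambda Y}EE^T\Big).$$
It is symplectic because $E^TE=0$.

Let $F_{g,n}$ be the sum (4.1) built from $R_A$, with $n$ legs $\lambda RE$. When $n=0$, we subtract the constant map contribution.

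At $A=A_\infty$ each leg is an insertion of $t'e$. The divisor and unit axioms give $t'^n\partial_t^n\hat F_g$, because the degree zero invariants with insertions are
$$\langle e,e,e\rangle_0=-\frac{c_1^2}h,\qquad\langle e\rangle_1=\frac1{24h}\int_Sc_4\big(T(K_S\times\mathbb C^2)\big)=\frac{c_2(h-\lambda^2)-c_1^2h}{24h}.$$

The vertices and legs do not depend on $A$. The $A$-derivative of an edge is $-h/Y$ times a product of two legs. Differentiating thus cuts an edge in all possible ways, which is (3.1). $\square$

The same formula gives $F_{0,3}=Y/h$.

## 5 Proof of the refined gap

### 5.1 A lemma on Hodge integrals

Put
$$b_k(z)=\frac a{a+k}=\frac1{1-kz/\lambda},\qquad k\ge0 .$$
Brackets without a superscript refer to $y=b_1$.

**Lemma 5.1.** *Let $2g-2+n>0$.*

*(i) $\langle b_{k_1},\dots,b_{k_n}\rangle_g=0$ whenever $0<\sum_ik_i<2g-2+n$.*

*(ii) $\lambda^n\langle b_0,\dots,b_0\rangle_g=(-1)^{g-1+n}(2g-3+n)!\,\gamma_g$.*

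The proof is in Appendix A.

Fix a conifold point, call its colour $c$, and drop the index $c$ from $\delta,p,\varpi,\mathcal L$. Let
$$\mathcal O=\mathbb C[[\delta]],\qquad\mathcal R=\Big\{\sum_{k\ge1}s_kb_k\ :\ s_k\in\delta^k\mathcal O\Big\}.$$
Modulo any power of $\delta$, these series are rational in $a$. Taking partial fractions in (4.2) and evaluating at $a=0$ gives
$$\mathcal Lf\in f(\delta)\,b_0+\mathcal R.\tag{5.1}$$

### 5.2 The vertex of colour $c$

**Lemma 5.2.** *Suppose all the $\phi_i$ lie in $\mathcal Ob_0+\mathcal R$, and at least one lies in $\mathcal R$. Then $\langle\phi_1,\dots,\phi_n\rangle_g^{y_c}\in\mathcal O$. Moreover*
$$\langle b_0,\dots,b_0\rangle^{y_c}_g\in p(\delta)^{2-2g-n}\langle b_0,\dots,b_0\rangle_g+\mathcal O.$$

**Proof.** First take $y=p(\delta)b_1$. Then
$$\langle\delta^{k_1}b_{k_1},\dots,\delta^{k_n}b_{k_n}\rangle^y_g=\delta^{\sum k_i}\,p(\delta)^{2-2g-n}\,\langle b_{k_1},\dots,b_{k_n}\rangle_g .$$
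By Lemma 5.1(i), this lies in $\mathcal O$ unless every $k_i$ is zero.

By (4.2) and (4.3), $y_c=\sum_{k\ge1}s_kb_k\in\mathcal R$. Evaluating $y_c/a$ at $a=0$ gives $\sum_ks_k/k=p(\delta)$. So $\eta=y_c-p(\delta)b_1$ is $O(\delta^2)$. Since $-zb_k=\frac\lambda k(b_0-b_k)$, the terms in $b_0$ cancel in $-z\eta$, and $-z\eta\in\mathcal R$.

The push-forward formula for $\kappa$ classes shows that the derivative of a bracket in the direction $\eta$ is an extra insertion of $-z\eta$. Hence
$$\langle\phi_1,\dots,\phi_n\rangle^{y+\eta}_g=\sum_{l\ge0}\frac1{l!}\,\big\langle\phi_1,\dots,\phi_n,(-z\eta)^{\otimes l}\big\rangle^y_g .$$
This converges $\delta$-adically, and every term with $l\geq1$ lies in $\mathcal O$. $\square$

### 5.3 The edges

**Lemma 5.3.** *Take $A=A_c$. Then all edges have coefficients in $\mathcal O$. Each edge is a convergent sum of tensor products in which every factor of colour $c$ lies in $\mathcal R$.*

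**Proof.** Since $\delta Y\to1/H_c\neq0$, the vectors $E^f$ and $\delta\tilde E$ generate $\mathcal O^\ell$. By (4.4) and (4.5), $R$ therefore has coefficients in $\mathcal O$.

The choice $A=A_c$ means that $\varpi'(\delta)-A\varpi(\delta)=0$. By (5.1), $\mathcal L\varpi'-A\mathcal L\varpi\in\mathcal R$. Since $b_k/a=(b_0-b_k)/k$, the whole row $c$ of $R$ lies in $\mathcal Ob_0+\mathcal R$.

The $(c,j)$ entry of $1-R(z)R(w)^T$ is thus $\sum_{k\ge0}b_k(z)\,n_k(w)$, with $n_k\in\delta^k\mathcal O[[w]]$. It vanishes at $z=-w$, and
$$b_k(z)-b_k(-w)=\tfrac k\lambda(z+w)\,b_k(z)\,b_k(-w).$$
Its quotient by $z+w$ is therefore
$$\sum_{k\ge1}\tfrac k\lambda\,b_k(z)\,b_k(-w)\,n_k(w).\tag{5.2}$$
This settles the case $j\ne c$.

For $j=c$, the series (5.2) is symmetric in $z,w$, so it equals $\sum_{k,l\ge1}v_{kl}\,b_k(z)b_l(w)$. In this case $n_k\in\delta^k(\mathcal Ob_0+\mathcal R)$. Taking the residue at $w=\lambda/l$ gives $v_{kl}\in\delta^{k+l}\mathcal O$. $\square$

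### 5.4 End of the proof of Theorem 3.4

Vertices of colour $j\ne c$ are regular at $\delta=0$, because $y_j(0)\ne0$ there. By (5.1), a leg of colour $c$ lies in $-\mathrm i\lambda\,t_c'\,b_0+\mathcal R$.

In a connected graph with at least one edge, every vertex of colour $c$ has an insertion from $\mathcal R$ by Lemma 5.3. Such a graph is regular by Lemma 5.2.

Only the graph with a single vertex of colour $c$ and no edge remains. Modulo $\mathcal O$, it contributes
$$(-\mathrm i\lambda t_c')^n\,p(\delta)^{2-2g-n}\langle b_0,\dots,b_0\rangle_g=t_c'^{\,n}\,(-1)^n(2g-3+n)!\,\gamma_g\,t_c^{2-2g-n},$$
by Lemma 5.1(ii). This is the stated polar part. $\square$

## 6 Proof of the main theorem

### 6.1 Reduction to two blowup equations

We shall use twice the following identity, valid for integers $N\ge-1$:
$$\frac{q_1^N}{(1-q_1)(1-q_2/q_1)}+\frac{q_2^N}{(1-q_1/q_2)(1-q_2)}-\frac1{(1-q_1)(1-q_2)}=-\sum_{\substack{i,j\ge0\\ i+j<N}}q_1^iq_2^j.\tag{6.1}$$
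Indeed, the first two terms add up to $\sum_{k>N}(q_1^k-q_2^k)/(q_1-q_2)$.

Apply (6.1) with $q_i=e^{k\epsilon_i}$, for $N$ and for $N-1$. For $N\ge0$ this gives
$$\frac1{l_N(x)}=(-1)^{\binom N2}\,Q_1^{N^2/2}\,e^{-\lambda\binom{N+1}3}\,\frac{Z^{[1]}_{\rm pert}(x+N\epsilon_1)\,Z^{[2]}_{\rm pert}(x+N\epsilon_2)}{Z_{\rm pert}(x)}.$$
Negative $N$ follows by reversing the signs of both weights. So Theorem 3.1(c) says that $Z=Z_{\rm Nek}$ satisfies
$$\sum_{\rho\in\mathbb Z+\nu}(-1)^{\lfloor\rho\rfloor}(Q_1Q_2)^{\rho^2}e^{-\lambda(4\rho^3-\rho)/3}\,\frac{Z^{[1]}(Qe^{2\rho\epsilon_1})\,Z^{[2]}(Qe^{2\rho\epsilon_2})}{Z(Q)}=1-2\nu.\tag{6.2}$$

**Lemma 6.1.** *Consider series $Z=1+O(Q)$ such that $h\log Z$ has coefficients in $\mathbb C[[\epsilon_1,\epsilon_2]]$. A solution of (6.2) for $\nu=0,\frac12$ is determined by the value of $h\log Z$ at $\epsilon=0$.*

**Proof.** Suppose the logarithms of two solutions first differ at $Q_1^{d_1}Q_2^{d_2}$, by $f=\phi/h$. With $d=d_1+d_2$, the two equations give
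$$f^{[1]}+f^{[2]}=f,\qquad \operatorname{sh}(2d\epsilon_1)f^{[1]}+\operatorname{sh}(2d\epsilon_2)f^{[2]}=0.$$
Let $\phi_0$ be the lowest homogeneous part of $\phi$. The second equation gives $\phi_0^{[1]}=\phi_0^{[2]}$. The first then shows that both equal $\phi_0$. A polynomial invariant under these two shears is constant, and this constant is zero by hypothesis. $\square$

By Theorem 3.1(a) and (b), it remains to prove (6.2) for $Z_{\rm GW}$.

### 6.2 Genus zero and genus one

Take $P=X_1+X_1^{-1}+m(X_2+X_2^{-1})$ with $0<m<1$. Then $Q_1=e^{2t}$ and $Q_2=m^2e^{2t}$, and the conifold points are $\pm2\pm2m$. Put
$$d_\pm^2=u^2-4(1\pm m)^2,\qquad\Delta=d_+^2d_-^2,\qquad\text{so that}\quad Y=8u/\Delta .$$

Let $K,K^*$ be the complete elliptic integrals of the first kind with parameters $16m/d_-^2$ and $1-16m/d_-^2$. Set
$$C=\frac{2K}{\pi d_-},\qquad T=\frac{2K^*}K .$$
The following facts are classical. We have $t'=-C$. The periods $C$ and $CT$ solve Legendre's equation, which, with its Wronskian, reads
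$$(C'/Y)'=-uC/8,\qquad 2\pi C^2T'=Y.\tag{6.3}$$
By Landen's transformation, the theta constants of nome $e^{-\pi T}$ satisfy
$$\theta_4=\Delta^{1/8}C^{1/2},\qquad\theta_2\theta_3=2\sqrt m\,C.\tag{6.4}$$
Along any path avoiding the $u_j$, we have $C\ne0$ and $\operatorname{Re}T>0$. At the conifold point $u=2+2m$, we have $\varpi=CT$ and $e^{-2\pi/T}=O(\delta)$.

Add $-2t^2\log m/h$ to $\hat F_0$, which changes no $F_{g,n}$. From $F_{0,3}=Y/h$, equation (6.3), and the behaviour at $u=\infty$, we get
$$h\,\partial_t^2\hat F_0=2\pi T.\tag{6.5}$$

**Lemma 6.2.** *Each $F_{g,n}(u,A_\infty)$ continues holomorphically along every path avoiding the $u_j$.*

**Proof.** The functions $1/t'$ and $\partial_mt$ continue holomorphically. By section 4.2, so does the restriction of $\Psi$ to $e^\perp$.

Let $o$ be the point class. Its pairings with $e^\perp$ fix $\Psi o$ up to a multiple of $E$. The condition $(o,o)=0$ is linear in this multiple, with nonzero coefficient, since $(e,e)=0\ne(e,o)$. So $\Psi$ is holomorphic.

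With $M=\mathrm{diag}(\lambda/\delta_j)$, the differential equation of section 4.1 becomes
$$[M,R]=z\,(R'+R\,\Psi'\Psi^{-1}).$$
The entries of $M$ are distinct, and $\Psi'\Psi^{-1}$ is antisymmetric. Order by order in $z$, this equation gives the off-diagonal entries of $R$ algebraically and the diagonal ones by integration. Hence $R$ is holomorphic, and so is the sum (4.1). $\square$

By (3.1), $\partial_u\hat F_1+A_\infty/2=F_{1,1}(u,0)$. This rational function vanishes at infinity. By Lemma 6.2, its poles are among the $u_j$. By Theorem 3.4 they are simple, with residue $-\gamma_1$. Fixing the constant at $u=\infty$, we get
$$\hat F_1=-\tfrac12\log C-\gamma_1\log\Delta .$$
Since $\gamma_1^{[1]}+\gamma_1^{[2]}-\gamma_1=\frac18$, equation (6.4) gives
$$\exp\big(\hat F_1^{[1]}+\hat F_1^{[2]}-\hat F_1\big)=1/\theta_4.\tag{6.6}$$

### 6.3 The blowup sum in an arbitrary frame

Fix $\nu$, put $\hat F=\sum_g\hbar^{2g-2}\hat F_g$, and define
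$$\mathcal B(t)=\sum_{\rho\in\mathbb Z+\nu}(-1)^{\lfloor\rho\rfloor}\exp\Big(\hat F^{[1]}(t+\hbar\epsilon_1\rho)+\hat F^{[2]}(t+\hbar\epsilon_2\rho)-\hat F(t)\Big).$$
For $k=0,1,2,3$, the sum $\epsilon_1^k/h^{[1]}+\epsilon_2^k/h^{[2]}$ equals $1/h,\ 0,\ -1,\ \lambda$ respectively. So $\mathcal B$ is a power series in $\hbar$, and the classical terms contribute
$$(Q_1Q_2)^{\rho^2}e^{-\hbar\lambda(4\rho^3-\rho)/3}.$$
Thus $\mathcal B$ is the left hand side of (6.2) for $Z_{\rm GW}$, with the weights scaled by $\hbar$.

Define a linear form $\mu_A$ on polynomials in $r$ by
$$\mu_A[e^{rv}]=\frac{e^{(A_\infty-A)v^2/2Y}}{\theta_4}\sum_{\rho\in\mathbb Z+\nu}(-1)^{\lfloor\rho\rfloor}\,e^{-\pi T\rho^2+\rho v/t'},$$
and set
$$\mathcal N_A(\xi)=\mu_A\Big[\mathcal W_A^{[1]}(\xi+\epsilon_1r)\,\mathcal W_A^{[2]}(\xi+\epsilon_2r)\Big].$$
Taylor's formula, with (6.5) and (6.6), gives
$$\mathcal N_{A_\infty}(\xi)=\mathcal B(t+\hbar t'\xi)\,\mathcal W_{A_\infty}(\xi).\tag{6.7}$$

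In the variables $\xi_i=\xi+\epsilon_ir$, we have
$$h^{[1]}\partial_{\xi_1}^2+h^{[2]}\partial_{\xi_2}^2=h\,\partial_\xi^2-\partial_r^2 .$$
Also $\partial_A\mu_A=-\frac1{2Y}\,\mu_A\circ\partial_r^2$. The terms in $\partial_r^2$ cancel, so $\mathcal N_A$ satisfies (3.1) as well.

**Lemma 6.3.** *At $A=0$, the coefficients of $\mathcal N_A$ and $\mathcal W_A$ are rational in $u$ and $\sqrt m$.*

**Proof.** For $\mathcal W_0$ this follows from section 4. It remains to treat the Taylor coefficients of $G=\mu_0[e^{rv}]$.

Put $\Sigma=A_\infty/Y$. On each term of $G$, the operator $\partial_v-\Sigma v$ acts as multiplication by $\rho/t'$. By (6.3) and (6.4),
$$\partial_uG=\Big[-\frac{A_\infty}2-\frac{\Delta'}{8\Delta}-\frac Y2(\partial_v-\Sigma v)^2-A_\infty v(\partial_v-\Sigma v)+\frac{\Sigma'}2v^2\Big]G.$$
Since $\Sigma'+A_\infty\Sigma=-u/8$, this simplifies to
$$\partial_uG=-\Big[\frac{\Delta'}{8\Delta}+\frac Y2\,\partial_v^2+\frac{uv^2}{16}\Big]G.$$
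All Taylor coefficients of $G$ therefore follow rationally from the first two. These are $(1,0)$ for $\nu=0$. For $\nu=\frac12$ they are $(0,-\sqrt m)$, by Jacobi's identity $\theta_1'=\theta_2\theta_3\theta_4$ and (6.4). $\square$

**Lemma 6.4.** *At $A=A_c$, each coefficient of $\mathcal N_A(0)/\mathcal W_A(0)$ stays bounded as $u$ decreases to $2+2m$.*

**Proof.** Here $t_c'=\mathrm iCT$, so (6.3) gives
$$\frac{A_\infty-A_c}{2Y}=-\frac1{4\pi TC^2}.$$
This cancels the Gaussian factor produced by Poisson summation. We obtain
$$\mu_{A_c}[f]=\sum_{\rho\in\mathbb Z+\frac12}w_\rho\,f(\rho/t_c'),\qquad|w_\rho|\le e^{-\pi(\rho^2-1/4)/T}\le(K_0\delta)^{n_\rho},$$
where $n_\rho=(\rho^2-\frac14)/2$ and $K_0$ is a constant.

By Theorem 3.4,
$$\frac{\mathcal W^{[1]}_{A_c}(\epsilon_1\rho/t_c')\,\mathcal W^{[2]}_{A_c}(\epsilon_2\rho/t_c')}{\mathcal W_{A_c}(0)}=\Pi_\rho\cdot\mathrm{Reg}_\rho .$$
Each $\hbar$-coefficient of $\mathrm{Reg}_\rho$ is polynomial in $\rho$ and holomorphic at $\delta=0$. The factor $\Pi_\rho$ collects the polar parts, which come from the formal series
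$$-\frac1{\operatorname{sh}(\hbar\epsilon_1\partial_{t_c})\operatorname{sh}(\hbar\epsilon_2\partial_{t_c})}\log t_c .$$

Apply (6.1) with $q_i=e^{\hbar\epsilon_i\partial_{t_c}}$ and $N=\rho-\frac12$, and keep the positive powers of $\hbar$. For $\rho>0$ this gives
$$\Pi_{\pm\rho}=\prod_{\substack{i,j\ge0\\i+j<\rho-1/2}}\Big(1\pm\hbar\,\frac{(i+\frac12)\epsilon_1+(j+\frac12)\epsilon_2}{t_c}\Big).$$
There are exactly $n_\rho$ factors. The coefficient of $\hbar^k$ is $O(|\rho|^{3k}\delta^{-k})$, and it vanishes for $k>n_\rho$. The bound on $w_\rho$ now shows that the sum over $\rho$ is bounded. $\square$

### 6.4 End of the proof of Theorem 3.2

Suppose that $\mathcal B-(1-2\nu)=\hbar^kb+O(\hbar^{k+1})$ for some $k\geq0$. By (6.7), the relation
$$\mathcal N_A(\xi)-(1-2\nu)\,\mathcal W_A(\xi)=\hbar^kb+O(\hbar^{k+1})$$
holds at $A=A_\infty$. The left hand side solves (3.1), and $b$ does not depend on $\xi$. The relation therefore holds for every $A$, and we read it in three frames.

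- At $A=0$, Lemma 6.3 shows that $b$ is rational in $u$ and $\sqrt m$.
- At $A=A_\infty$, Lemma 6.2 and $\operatorname{Re}T>0$ show that $b$ has no finite pole outside the $u_j$.
- At $A=A_c$, Lemma 6.4 shows that $b$ has no pole along $u=2+2m$.

By the form of (6.2), $(u/\sqrt m)^{2\nu}b$ is a power series in $u^{-2}$ whose coefficients are polynomials in $m^2$. The symmetries $u\to-u$ and $m\to-m$ then exclude poles at the other three conifold points. The same expression shows that $b\to0$ as $u\to\infty$.

So $b$ is a polynomial in $u$ that vanishes at infinity, and $b=0$. By induction on $k$, $Z_{\rm GW}$ satisfies (6.2). Lemma 6.1 concludes the proof. $\square$

## 7 Conclusion

Nekrasov's $SU(2)$ partition function counts stable maps for all values of the two weights. The refined gap holds for all five local toric del Pezzo surfaces, and its coefficient is an intersection number of one spectral curve.

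We have proved the correspondence itself only for $\mathbb P^1\times\mathbb P^1$. For the other four surfaces, sections 4 and 5 supply the anomaly equation and the gap. The remaining step is to find enough blowup equations and to prove them on both sides.

## Appendix A. Proof of Lemma 5.1

### Removing the insertions $b_0$

Since $\kappa_k=\pi^*\kappa_k+\psi_{n+1}^k$, the class $y(\psi_{n+1})e^{\sum\tilde t_k\kappa_k}$ is a pull-back. The insertions $y$ and $zy$ therefore obey the string and dilaton equations. For $y=b_1$ we have $b_0=y-zy/\lambda$, and $(b_k-1)/z=kb_k/\lambda$. Hence, for $2g-2+n>0$,
$$\lambda\,\langle b_0,b_{k_1},\dots,b_{k_n}\rangle_g=\Big(\sum_ik_i-(2g-2+n)\Big)\langle b_{k_1},\dots,b_{k_n}\rangle_g .$$
The case $(g,n)=(0,3)$ is immediate. It is thus enough to prove (i) when all $k_i\ge1$, and (ii) when $n=1$.

### The spectral curve

Both statements are rational in the weights, so we may take $\epsilon_1,\epsilon_2>0$ with irrational ratio. Consider the curve
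$$x=-\epsilon_1\log\zeta-\epsilon_2\log(1-\zeta),\qquad y=\zeta,\qquad B=\frac{d\zeta_1d\zeta_2}{(\zeta_1-\zeta_2)^2}.$$
Its only branchpoint is $\zeta_0=-\epsilon_1/\lambda$.

With $-\log\zeta$ in place of $y$, this is the framed vertex. By [E], its class is $\Lambda(\lambda)\Lambda(\epsilon_1)\Lambda(\epsilon_2)$ in the basis $d(-\partial_x)^d\xi_0$, where $\xi_0=1/(\zeta-\zeta_0)$. By the main theorem of [E], changing $y$ multiplies $e^{-\sum\tilde t_kz^k}$ by the ratio of the Laplace transforms of $dy$. Up to sign, this ratio is
$$\frac{\int_0^1e^{-x/z}\,d\zeta}{\int_0^1e^{-x/z}\,d\zeta/\zeta}=\frac{\epsilon_1}{z-\lambda}=\zeta_0\,b_1(z).$$
The correlators of topological recursion are therefore
$$W_n^{(g)}=K_{g,n}\sum_{d_1,\dots,d_n}\langle z^{d_1},\dots,z^{d_n}\rangle_g\,\prod_id\big[(-\partial_x)^{d_i}\xi_0(\zeta_i)\big],\tag{A.1}$$
with constants $K_{g,n}\ne0$.

Since $dy$ has no zero, the logarithmic $x$–$y$ swap theorem of [ABDKS] gives a second formula. Put $\mathsf S(s)=\operatorname{sh}(s)/s$ and
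$$\hat x=-\frac{\epsilon_1}{\mathsf S(\hbar\partial_\zeta/\epsilon_1)}\log\zeta-\frac{\epsilon_2}{\mathsf S(\hbar\partial_\zeta/\epsilon_2)}\log(1-\zeta),\qquad\mathsf X(v,\zeta)=\mathsf S(v\hbar\partial_\zeta)\,\hat x-x .$$
Then, up to an overall sign,
$$W_n^{(g)}=[\hbar^{2g-2+n}]\prod_i\Big(\sum_{k\ge0}\big(-d_i\tfrac1{dx_i}\big)^k[v_i^k]\;e^{v_i\mathsf X(v_i,\zeta_i)}d\zeta_i\Big)\sum_\sigma\prod_i\frac1{\zeta_i-\zeta_{\sigma(i)}+\frac\hbar2(v_i+v_{\sigma(i)})}.\tag{A.2}$$
Here $\sigma$ runs over the $n$-cycles, and the operators act on everything to their right.

### Proof of (i)

Scale all the $\zeta_i$ by $L\to\infty$. In (A.2), each power of $\hbar$ comes with a factor $O(1/L)$, and the operator $d\frac1{dx}$ does not raise the order in $L$. So the differential $W_n^{(g)}$ is $O(L^{2-2g-n})$.

At infinity we use the local coordinate $w=\zeta^{-1}(1-1/\zeta)^{\epsilon_2/\lambda}$, for which $-\partial_x=\lambda^{-1}w\partial_w$. Since $\xi_0\,dx=-\lambda\,d\zeta/(\zeta(1-\zeta))$, a residue computation gives
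$$\xi_0=\sum_{k\ge1}C_kw^k,\qquad C_k=\prod_{i=1}^{k-1}\Big(1+\frac{k\epsilon_2}{i\lambda}\Big)\ne0 .$$
By (A.1), the coefficient of $\prod_id(w_i^{k_i})$ in $W_n^{(g)}$ is $K_{g,n}\langle b_{k_1},\dots,b_{k_n}\rangle_g\prod_iC_{k_i}$. It must vanish when $\sum_ik_i<2g-2+n$.

### Proof of (ii)

Let $n=1$ and $g\geq1$. Put $\alpha_i=-v\epsilon_i$, so that $e^{vx}=\zeta^{\alpha_1}(1-\zeta)^{\alpha_2}$. For $v\ll0$, integrate (A.1) and (A.2) against $e^{vx}$ along a path from $0$ to $1$ avoiding $\zeta_0$. Integration by parts gives
$$K_g\sum_d\langle z^d\rangle_g\,v^d=\frac{[\hbar^{2g}]\int_0^1e^{vx+v\mathsf X}\,d\zeta}{-\lambda\,v^2\,\mathrm B(\alpha_1,\alpha_2)},\tag{A.3}$$
where $K_g=\pm K_{g,1}$ and $\mathrm B$ is Euler's Beta function. Both sides are rational in $v$.

First let $v\to-\infty$. The top term of $[\hbar^{2g}]e^{v\mathsf X}$ is $(v^3x''/24)^g/g!$, and $x''(\zeta_0)=-\lambda^3/h$. So the right hand side is asymptotic to
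$$\frac{(-\lambda^3/h)^{g-1}}{24^gg!}\,v^{3g-2}.$$
On the left, $\langle z^{3g-2}\rangle_g=(h\lambda^3)^{g-1}/(24^gg!)$. Therefore $K_g=(-h^{-2})^{g-1}$.

Now let $v\to0$, and write $1/\mathsf S(s)=\sum_ks_ks^k$, where only even $k$ occur. Then
$$\mathsf X|_{v=0}=\sum_{k\ge2}s_k(k-1)!\,\hbar^k\Big(\frac{\epsilon_1^{1-k}}{\zeta^k}+\frac{\epsilon_2^{1-k}}{(1-\zeta)^k}\Big).$$
The integrals $I_{k,l}=\mathrm B(\alpha_1-k+1,\alpha_2-l+1)$ satisfy, for $k,l\ge2$,
$$I_{k,0}\to\frac\lambda{(k-1)\epsilon_1},\qquad I_{0,l}\to\frac\lambda{(l-1)\epsilon_2},\qquad vI_{k,l}\to\frac\lambda h\,\frac{(k+l-2)!}{(k-1)!\,(l-1)!}.$$
At order $v$, only the linear terms of $e^{v\mathsf X}$ and its mixed quadratic term contribute. The numerator of (A.3) is thus
$$v\lambda\,(2g-2)!\sum_{k+l=2g}s_ks_l\,\epsilon_1^{-k}\epsilon_2^{-l}+O(v^2)=v\lambda\,(2g-2)!\,h^{1-2g}\gamma_g+O(v^2).$$
The denominator is $-\lambda^2v/h+O(v^2)$. Hence $\lambda\langle b_0\rangle_g=(-1)^g(2g-2)!\,\gamma_g$, which is (ii). $\square$
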